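\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Compressed Sensing Off the Grid with\\ Optimal Sample Size and Finer Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
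\maketitle

\begin{abstract}
We study the recovery of $s$ complex sinusoids with continuous frequencies from a random subset of $n$ consecutive samples. We prove that atomic norm minimization succeeds with probability $1-\delta$ from $O(s\log(n/\delta))$ samples, for arbitrary coefficients, when the frequencies are $2.4/n$ apart. A matching lower bound shows that this sample size is optimal for the method. The separation is smaller than the best previous requirement, about $2.52/n$, even when every sample is observed. We also show that the constant $2.4$ cannot be brought arbitrarily close to $2$, which disproves the conjectured resolution limit of total variation minimization. The dual certificate is assembled from a partition of unity by trigonometric polynomials, obtained by deforming a Gram matrix into the identity.
\end{abstract}

\section{Introduction}

A signal of length $n$ with $s$ frequencies on the Fourier grid can be recovered from $O(s\log n)$ random samples, whatever its coefficients are~\cite{CRT}. Physical frequencies seldom lie on a grid. Tang, Bhaskar, Shah and Recht~\cite{TBSR} showed that convex optimization still works for the continuous model
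\begin{equation}\label{eq:model}
x_j^\star=\sum_{k=1}^s c_k e^{i2\pi f_kj},\qquad j=0,\dots,n-1,
\end{equation}
where $c_k\neq0$ and $\Omega=\{f_1,\dots,f_s\}\subset\R/\Z$. Write $\Delta_f$ for the least wrap-around distance between two of the frequencies. Their theorem assumes that $\Delta_f\ge1/\lfloor(n-1)/4\rfloor$, that the phases of the $c_k$ are independent and uniform, and that the number of samples is at least
\[
C\max\Big\{\log^2\frac n\delta,\ s\log\frac s\delta\log\frac n\delta\Big\},
\]
where $\delta$ is the probability of failure.

Later work weakened these assumptions separately. Fernandez-Granda~\cite{FG} reduced the separation from about $4/n$ to about $2.52/n$. Poon, Keriven and Peyr\'e~\cite{PKP} removed the random phases, using on the order of $s\log s\log(s/\delta)+s\log(n/\delta)$ samples. Our main result improves on both.

\begin{theorem}\label{thm:main}
There is a numerical constant $C$ with the following property. Let $x^\star$ be any signal of the form \eqref{eq:model} with
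\[
\Delta_f\ge\frac{2.4}{n},
\]
and let $0<\delta\le1/2$. Observe $x^\star$ on a uniformly random set $T\subset\{0,\dots,n-1\}$ of size
\[
m\ge C\,s\log\frac n\delta .
\]
Then, with probability at least $1-\delta$, atomic norm minimization recovers $x^\star$, its frequencies and its coefficients exactly.
\end{theorem}

\begin{remark}{\bf (Sample Size)}
When $s$ is a fixed power of $n$, the theorem saves a factor of $\log n$ over both \cite{TBSR} and \cite{PKP}. Only the constant can be improved further: by Theorem~\ref{thm:samples}, the method needs a constant multiple of $\min\{n,s\log(n/\delta)\}$ samples.
\end{remark}

\begin{remark}{\bf (Resolution)}
With complete data and $n=2f_c+1$, we obtain recovery at separation $1.2/f_c$ for every $f_c$ (Corollary~\ref{cor:full}). The previous bound was $1.26/f_c$ for $f_c\ge10^3$~\cite{FG}. The asymptotic threshold was conjectured to be $1/f_c$; see~\cite{FG,FD}. Theorem~\ref{thm:resolution} shows that it exceeds $1/f_c$ by a constant factor.
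\end{remark}

\begin{remark}{\bf (Arbitrary Signs)}
The only randomness is in $T$. As in \cite{TBSR,PKP}, the signal is fixed before $T$ is drawn.
\end{remark}

Section~\ref{sec:atomic} describes the convex program and states our deterministic result and the two lower bounds. Section~\ref{sec:prior} discusses earlier work. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and the lower bounds in Section~\ref{sec:lower}. Two computations are deferred to the appendices.

\section{The Atomic Norm and Dual Certificates}\label{sec:atomic}

The atomic norm $\|x\|_{\mathcal A}$ of $x\in\C^n$ is the least total variation of a complex measure $\mu$ on $\R/\Z$ with moments $\int e^{i2\pi fj}d\mu(f)=x_j$. Minimizing it subject to the observations therefore amounts to solving
\begin{equation}\label{eq:tv}
\operatorname*{minimize}_\mu\ \|\mu\|_{\TV}\qquad\text{subject to}\quad\int e^{i2\pi fj}\,d\mu(f)=x^\star_j,\quad j\in T .
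\end{equation}
We say that \emph{recovery succeeds} if $\mu^\star=\sum_kc_k\delta_{f_k}$ is the unique solution of \eqref{eq:tv}. This is the conclusion of Theorem~\ref{thm:main}. It implies that $x^\star$ is the unique vector of least atomic norm that fits the data. That vector is computed by a semidefinite program \cite[Proposition~2.1]{TBSR}, whose dual locates the frequencies when a certificate as in part (i) below exists \cite[Proposition~2.5]{TBSR}.

\subsection{Duality}

A trigonometric polynomial is \emph{supported on $T$} if it has the form $\sum_{j\in T}q_je^{i2\pi jf}$. Put $u_k=\bar c_k/|c_k|$. The following criterion is standard.

\begin{proposition}\label{prop:dual}
(i) Suppose that some $Q$ supported on $T$ satisfies $Q(f_k)=u_k$ for all $k$ and $|Q|<1$ outside $\Omega$. Suppose also that polynomials supported on $T$ can take arbitrary values on $\Omega$. Then recovery succeeds.

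(ii) If $\mu^\star$ solves \eqref{eq:tv}, then some $Q$ supported on $T$ satisfies $Q(f_k)=u_k$ for all $k$ and $\|Q\|_\infty\le1$.
\end{proposition}

\begin{proof}
(i) Every feasible $\mu$ obeys $\|\mu\|_{\TV}\ge\int|Q|\,d|\mu|\ge|\int Q\,d\mu|=\|\mu^\star\|_{\TV}$. Equality forces $\mu$ to be carried by $\Omega$, and the second assumption then gives $\mu=\mu^\star$.

(ii) By the Hahn--Banach and Riesz theorems, the value of \eqref{eq:tv} is the norm of the functional $Q\mapsto\int Q\,d\mu^\star$ on the polynomials supported on $T$. Hence some $Q$ with $\|Q\|_\infty\le1$ has $\sum_kc_kQ(f_k)=\sum_k|c_k|$.
\end{proof}

\subsection{One Construction for All Signs}

Our certificates for different sign patterns all come from one family of polynomials.

\begin{theorem}\label{thm:partition}
Let $0<\Delta\le1$, and let $f_1,\dots,f_s\in\R/\Z$ have pairwise distances at least $\Delta$. There are trigonometric polynomials $H_1,\dots,H_s$ of degree at most $1.199/\Delta$ such that
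\[
H_k\ge0,\qquad\sum_{k=1}^sH_k\le1,\qquad H_k(f_j)=\one_{j=k}.
\]
\end{theorem}

\begin{corollary}\label{cor:full}
If all $n=2f_c+1\ge3$ samples are observed and $\Delta_f\ge1.2/f_c$, then recovery succeeds.
\end{corollary}

\begin{proof}
Multiplying all measures by a character shifts the index set, so we may take $T=\{-f_c,\dots,f_c\}$. Theorem~\ref{thm:partition} gives $H_k$ of degree at most $f_c-1$; if $s=1$, take $H_1=1$. Apply Proposition~\ref{prop:dual}(i) with $Q(f)=\sum_ku_kH_k(f)\cos^2\pi(f-f_k)$.
\end{proof}

\subsection{The Limits of Atomic Norm Minimization}

The next two theorems bound how far the hypotheses of Theorem~\ref{thm:main} can be relaxed.

\begin{theorem}\label{thm:samples}
Let $2\le s\le n/3$, $0<\delta\le1/2$ and $m\le\frac1{100}\min\{n,s\log(n/\delta)\}$. There is a signal with at most $s$ frequencies and $\Delta_f\ge3/n$ for which recovery from $m$ uniformly random samples fails with probability greater than $\delta$.
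\end{theorem}

\begin{theorem}\label{thm:resolution}
There are constants $\sigma>1$ and $s_0$ with the following property. For every sufficiently large $n$, there is a signal with $s_0$ frequencies and $\Delta_f\ge2\sigma/(n-1)$ such that $\mu^\star$ does not solve \eqref{eq:tv} for any $T\subset\{0,\dots,n-1\}$.
\end{theorem}

\section{Prior Art and Sources of Ideas}\label{sec:prior}

Cand\`es and Fernandez-Granda~\cite{CFG} proved recovery from complete data at separation $2/f_c$. They interpolated the signs by translates of a kernel and its derivative, and then estimated the interpolant near to and far from $\Omega$. The certificate of \cite{TBSR} is a randomized version of theirs. The constant $1.26$ of \cite{FG} comes from an optimized kernel, and that paper notes that it carries over to the setting of \cite{TBSR}.

The closest result for arbitrary signs is \cite{PKP}. It draws the indices from a tapered distribution and requires a sufficiently large multiple of $1/n$ as separation. It also treats noise and higher dimensions, which we do not. The order $s\log n$ was known for Gaussian measurements~\cite{HS}. For observed entries, Hankel matrix completion uses $O(s\log^4n)$ samples under an incoherence condition~\cite{CC}.

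On the negative side, Moitra~\cite{Moitra} showed that the problem is exponentially ill conditioned below $1/f_c$. Ferreira Da Costa and Dai~\cite{FD} showed that \eqref{eq:tv} can fail at separation $1/f_c-O(1/f_c^2)$. They used equally spaced frequencies with one larger gap, and a degree equal to the number of frequencies. We borrow this configuration for Theorem~\ref{thm:resolution}. To pass beyond $1/f_c$, we find an obstruction that survives when the gap is shorter than two spacings, and then repeat the configuration periodically.

Three further ideas come from elsewhere. Following a Gram matrix under a semidefinite constraint on its increments is the method of Barnum, Saks and Szegedy in quantum query complexity~\cite{BSS}; see also \cite{BR,BY}. Lemma~\ref{lem:flow} adapts it to bandlimited interpolation. Proving matrix inequalities by one-sided bandlimited approximation goes back to Beurling and Selberg~\cite{Vaaler}. It was developed for truncated powers by Littmann~\cite{Littmann} and brought to super-resolution in \cite{Moitra}. Finally, our sampling argument is a variant of the golfing scheme of Gross~\cite{Gross}, including the rejection of bad batches, as used in \cite{CP,PKP}. Our modification is to feed the target into the scheme in logarithmically many equal pieces, so that every batch can have size $O(s)$.

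\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove Theorem~\ref{thm:partition}. Localizing the polynomials $H_k$ then gives a certificate for complete data with a quantitative margin, together with an interpolation operator. Finally we approximate the certificate uniformly by a polynomial supported on $T$ that has the same values and derivatives on $\Omega$.

\subsection{The Case of Complete Data}

We begin on the real line. Fix finitely many real numbers $\xi_k$ with $|\xi_j-\xi_k|\ge1$ for $j\ne k$. Let $D=\operatorname{diag}(\xi_k)$, write $[D,Y]=DY-YD$, and let $\mathbf e_k$ be the standard basis vectors. Define a probability density on $[0,1]$ and an even entire function by
\[
\rho(y)=\tfrac12+3y(1-y),\qquad\kappa(z)=\int_0^1\rho(y)e^{-i2\pi z(y-1/2)}\,dy .
\]
The first lemma says that the time needed to deform the Gram matrix of $\kappa$ into the identity bounds the extra bandwidth needed for interpolation.

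\begin{lemma}\label{lem:flow}
For $0\le t\le\tau$, let $G(t)\succ0$ be continuously differentiable and let $Y(t)$ be continuous and Hermitian. Suppose that
\[
G(0)=[\kappa(\xi_j-\xi_k)]_{jk},\qquad G(\tau)=I,\qquad G'=i\pi[D,Y],\qquad-G\preceq Y\preceq G .
\]
Then there is an entire vector-valued function $p$ with $p(\xi_k)=\mathbf e_k$ for all $k$ and
\[
\|p(z)\|_2^2\le e^{2\pi(1+\tau)|\Im z|},\qquad z\in\C .
\]
\end{lemma}

\begin{proof}
Let $p(t,z)$ solve the linear differential equation
\[
G\,\partial_tp=-i\pi Y(zI-D)p,\qquad p(0,z)=G(0)^{-1}\big(\kappa(z-\xi_j)\big)_j .
\]
The solution is entire in $z$. For $z=\xi_k$ it is the constant vector $\mathbf e_k$.

Put $\psi_z(y)=e^{-i2\pi z(y-1/2)}$. The entries of $p(0,z)$ are the coefficients of the orthogonal projection of $\psi_z$ onto the span of the $\psi_{\xi_j}$ in $L^2(\rho)$. So at $t=0$ we have $p^*Gp\le\|\psi_z\|_{L^2(\rho)}^2\le e^{2\pi|\Im z|}$. Moreover,
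\begin{align*}
\partial_t(p^*Gp)&=p^*\big(i\pi[D,Y]-i\pi Y(zI-D)+i\pi(\bar zI-D)Y\big)p\\
&=2\pi(\Im z)\,p^*Yp\ \le\ 2\pi|\Im z|\,p^*Gp .
\end{align*}
By Gronwall's inequality, $p(\tau,\cdot)$ has the required properties.
\end{proof}

To construct such a path, associate with each real polynomial $\Phi$ the function
\[
\widetilde\Phi(\xi)=\sum_{r\ge0}\frac{\Phi^{(r)}(0)-\Phi^{(r)}(1)}{(i2\pi\xi)^{r+1}},\qquad\xi\ne0 .
\]
At nonzero integers it gives the Fourier coefficients of $\Phi$ on $[0,1]$. Let $\cN[\Phi]$ be the Hermitian matrix with diagonal entries $\int_0^1\Phi$ and off-diagonal entries $\widetilde\Phi(\xi_j-\xi_k)$. The map $\cN$ is linear and $\cN[1]=I$. We apply it to
\[
F(y)=\tfrac12y^2(1-y)(3-y),
\]
which satisfies $F(0)=F(1)=0$ and $F'(y)-F'(y+1)=2\rho(y)$. These two properties give, respectively,
\begin{equation}\label{eq:identities}
\cN[F']=i2\pi\big[D,\cN[F]\big],\qquad\kappa(\xi)=\Re\big(e^{i\pi\xi}\widetilde{F'}(\xi)\big)\quad(\xi\in\R\setminus\{0\}).
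\end{equation}
For the second identity, integrate by parts in the definition of $\kappa$ and use $\rho^{(r)}(1)=(-1)^r\rho^{(r)}(0)$.

The separation of the $\xi_k$ enters through the next lemma, which is proved in Appendix~\ref{app:positive}.

\begin{lemma}\label{lem:positive}
We have $\cN[F]\succeq0$. There is also a continuous function $v:[0,1]\to(0,\infty)$ such that $\tau:=\int_0^1d\lambda/v(\lambda)<0.199$ and
\[
\cN[1+\lambda F'-v(\lambda)F]\succeq0,\qquad0\le\lambda\le1 .
\]
\end{lemma}

Let $\lambda(t)$ solve $\lambda'=-v(\lambda)$ with $\lambda(0)=1$, so that $\lambda(\tau)=0$. Put
\[
W=I+\lambda\,\cN[F'],\qquad X=v(\lambda)\,\cN[F],\qquad U=e^{i\pi(1+t)D}.
\]
Lemma~\ref{lem:positive} says that $0\preceq X\preceq W$, and \eqref{eq:identities} gives $W'=-i2\pi[D,X]$. Hence $G_1=UWU^*$ and $Y_1=U(W-2X)U^*$ satisfy
\[
G_1'=i\pi[D,Y_1],\qquad-G_1\preceq Y_1\preceq G_1 .
\]
The same relations hold for the pair $(\overline{G_1},-\overline{Y_1})$, where the bar is entrywise conjugation. They therefore hold for
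\[
G=\tfrac12(G_1+\overline{G_1}),\qquad Y=\tfrac12(Y_1-\overline{Y_1}).
\]
Clearly $G(\tau)=I$. By \eqref{eq:identities}, $G(0)=[\kappa(\xi_j-\xi_k)]$, which is positive definite because the $\psi_{\xi_j}$ are linearly independent. For $t>0$ we have $W=\lambda W(0)+(1-\lambda)I\succ0$, so $G\succ0$. Thus Lemma~\ref{lem:flow} applies, with $1+\tau<1.199$.

It remains to return to the circle. Let $\cB_\sigma$ be the set of entire functions with $|g(z)|\le e^{2\pi\sigma|\Im z|}$.

\begin{lemma}\label{lem:periodize}
Let $L>0$ and $g_R\in\cB_\sigma$ for $R=1,2,\dots$. Every subsequence of the averages $R^{-1}\sum_{l=0}^{R-1}g_R(z+lL)$ has a further subsequence converging pointwise to a function of the form $\sum_{|j|\le\sigma L}a_je^{i2\pi jz/L}$.
\end{lemma}

\begin{proof}
The averages lie in $\cB_\sigma$, so Montel's theorem provides a limit in $\cB_\sigma$. A shift by $L$ changes the $R$th average by at most $2/R$ on $\R$, so the limit has period $L$. Moving the line of integration to $\Im z\to\pm\infty$ shows that its Fourier coefficients vanish for $|j|>\sigma L$.
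\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Let $L=1/\Delta$ and represent the $f_k$ in $[0,1)$. The points $L(f_k+l)$, with $1\le k\le s$ and $0\le l<R$, are at least one unit apart. Let $p=(p_{k,l})$ be the function just constructed for these points, and put
\[
g_{k,R}(z)=\sum_{l=0}^{R-1}p_{k,l}(z)\,\overline{p_{k,l}(\bar z)} .
\]
By the Cauchy--Schwarz inequality, $g_{k,R}\in\cB_{1.199}$. On $\R$ these functions are nonnegative and their sum over $k$ is at most one. Also $g_{k,R}(Lf_j+lL)=\one_{j=k}$ for $0\le l<R$. Apply Lemma~\ref{lem:periodize} along a subsequence common to all $k$, and let $H_k(f)$ be the value of the $k$th limit at $z=Lf$.
\end{proof}

\subsection{Localized Interpolation}

Assume now the hypotheses of Theorem~\ref{thm:main}. Since $n\ge m\ge C\log2$, we may suppose that $n$ exceeds any given numerical constant. Shift the indices by $\lfloor(n-1)/2\rfloor$, absorbing the resulting phases into the $c_k$. The new index set $J$ lies in $[-n/2,n/2]$ and contains all integers $j$ with $|j|\le n/2-1$. For the rest of this section all polynomials are supported on $J$. In particular they obey Bernstein's inequality $\|P'\|_\infty\le\pi n\|P\|_\infty$.

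Take $H_k$ from Theorem~\ref{thm:partition} with $\Delta=2.4/n$. Their degrees are at most $n/2-n/2400$. Let $M=\lfloor n/10^4\rfloor$ and
\[
K(f)=\Big(\frac{\sin\pi Mf}{M\sin\pi f}\Big)^2,\quad U_k(f)=H_k(f)K(f-f_k),\quad V_k(f)=U_k(f)\sin2\pi M(f-f_k).
\]
The extra factors raise the degree by less than $2M$, so $U_k$ and $V_k$ are supported on $J$.

For $1/M\le|f|\le1/2$ we have $K(f)\le1/4$. For $|f|\le1/M$, the identity
\[
1-K(f)=\frac2M\sum_{|j|<M}\Big(1-\frac{|j|}M\Big)\sin^2\pi jf
\]
shows that $1-K(f)$ is at least a constant multiple of $M^2f^2$. Let $d(f)$ be the distance from $f$ to $\Omega$. Since $\sum_kH_k\le1$, the polynomial $Q_0=\sum_ku_kU_k$ satisfies
\begin{equation}\label{eq:margin}
|Q_0(f)|\le\max_kK(f-f_k)\le1-c_0\min\{1,n^2d(f)^2\}
\end{equation}
for a numerical constant $c_0\in(0,1)$.

Define linear maps from polynomials to $\C^{2s}$ and back by
\[
\cD P=\Big(\big(P(f_k)\big)_k,\ \Big(\frac{P'(f_k)}{2\pi M}\Big)_k\Big),\qquad\cR w=\sum_{k=1}^s(w_kU_k+w_{s+k}V_k).
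\]
Because $0\le U_k\le1$ and $U_k(f_j)=\one_{j=k}$, the derivative of $U_k$ vanishes on $\Omega$. It follows that $\cD\cR=I$. Put $\Pi=\cR\cD$, so that $\cD(I-\Pi)=0$. For a polynomial $P$ with coefficient vector $\hat P$, define
\[
\|P\|_\star=\max\Big\{\sqrt{\frac ns}\,\|\hat P\|_2,\ \frac ns\,\|\hat P\|_\infty\Big\}.
\]
Note that $\|P\|_\infty\le s\|P\|_\star$.

\begin{lemma}\label{lem:operators}
There is a numerical constant $C_0\ge1$ such that
\[
\|\cR w\|_\star\le\frac{C_0}{\sqrt s}\|w\|_2,\qquad\|\cD P\|_2\le C_0\sqrt s\,\|P\|_\infty,\qquad\|\Pi P\|_\infty\le C_0\|P\|_\infty .
\]
\end{lemma}

\begin{proof}
Put $b_k=|w_k|+|w_{s+k}|$. Then $|\cR w|\le\sum_kb_kU_k$. Since $\sum_kU_k\le1$, this gives $|\cR w|^2\le\sum_kb_k^2U_k$ and $\|\cR w\|_\infty\le2\|w\|_\infty$. Using $\int U_k\le\int K=1/M$, we get
\[
\|\widehat{\cR w}\|_2^2\le2\|w\|_2^2/M,\qquad\|\widehat{\cR w}\|_\infty\le\int|\cR w|\le\sqrt{2s}\,\|w\|_2/M .
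\]
Bernstein's inequality gives $\|\cD P\|_\infty\le\frac n{2M}\|P\|_\infty$. All three claims follow because $n/M$ is bounded.
\end{proof}

\subsection{Batch Observation Model}

Draw $m$ independent uniform indices from $J$, and enlarge the set of values drawn to size $m$ by adding further indices uniformly at random. By symmetry the result is distributed as $T$. We may therefore assume that $T$ contains $m$ independent uniform draws.

Fix an integer $\beta\ge4C_0^2$ and group the draws into batches of size $b=\beta^2s$. A batch $j_1,\dots,j_b$ defines the operator
\[
SP(f)=\frac nb\sum_{r=1}^b\hat P_{j_r}e^{i2\pi j_rf}.
\]
The polynomial $SP$ is supported on $T$, and $\E\,SP=P$.

\begin{lemma}\label{lem:batch}
For fixed $f$ and fixed $P$ with $\|P\|_\star=1$,
\[
\mathbb P\big(\|\Pi(SP-P)\|_\star>\tfrac12\big)\le\tfrac14,\qquad\E\,e^{\beta|(SP-P)(f)|}\le e^4 .
\]
\end{lemma}

\begin{proof}
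By independence and Lemma~\ref{lem:operators},
\[
\E\|\cD(SP-P)\|_2^2\le\frac nb\|\hat P\|_2^2\,C_0^2s\le\frac{C_0^2s}{\beta^2}.
\]
Hence $\E\|\Pi(SP-P)\|_\star^2\le C_0^4/\beta^2\le1/16$, and Markov's inequality gives the first claim.

Let $Z=(SP-P)(f)$ and $\zeta\in\{\pm1\pm i\}$. Then $\beta\Re(\zeta Z)$ is a sum of independent centered terms. Each is bounded by $2\sqrt2\,\beta s/b\le1$, and their total variance is at most $2\beta^2s/b=2$. The inequality $e^t\le1+t+t^2$ for $|t|\le1$ gives $\E e^{\beta\Re(\zeta Z)}\le e^2$. Finally, $|Z|\le\max_\zeta\Re(\zeta Z)$ and $4e^2\le e^4$.
\end{proof}

\subsection{Random Approximation}

\begin{proposition}\label{prop:golf}
For every $\eta>0$ there is $C(\eta)$ such that the following holds when $m\ge C(\eta)s\log(n/\delta)$. For each fixed $P$ with $\|P\|_\star\le C_0$, with probability at least $1-\delta/(3n)$ there is $P^\sharp$ supported on $T$ with
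\[
\|P^\sharp-P\|_\infty\le\eta,\qquad\|\cD(P^\sharp-P)\|_1\le\eta .
\]
\end{proposition}

\begin{proof}
After rescaling $\eta$, we may assume $\|P\|_\star\le1$. Let $\ell=\lceil4\log_2(n/\delta)\rceil$. We use at most $8\ell$ batches to run $2\ell$ stages, starting from $P_1=P/\ell$. At stage $r$, examine fresh batches until one satisfies
\[
\|\Pi(SP_r-P_r)\|_\star\le\tfrac12\|P_r\|_\star .
\]
Accept that batch and set
\[
E_r=SP_r-P_r,\qquad P_{r+1}=-\Pi E_r+\one_{r<\ell}\,P/\ell .
\]
Given the past, each batch is rejected with probability at most $1/4$. Running out of batches requires at least $6\ell$ rejections, so it has probability at most $2^{8\ell}4^{-6\ell}=2^{-4\ell}$.

By induction $\|P_r\|_\star\le2/\ell$ for all $r$. From stage $\ell$ onward the norm is at least halved at each stage, so $\|P_{2\ell+1}\|_\star\le2^{-\ell}$. Put $E=\sum_{r\le2\ell}E_r$. Summing the recursion shows that
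\begin{equation}\label{eq:telescope}
P^\sharp:=\sum_{r=1}^{2\ell}(P_r+E_r)=P+(I-\Pi)E-P_{2\ell+1},
\end{equation}
and $P^\sharp$ is supported on $T$.

We next bound $E$. If batch number $t$ is examined at stage $r$, let $Z_t=(SP_r-P_r)/\|P_r\|_\star$ be its normalized error, whether or not it is accepted. Let $Z_t=0$ if the batch is never examined or if $P_r=0$. The polynomial to which a batch is applied depends only on earlier batches. Applying Lemma~\ref{lem:batch} conditionally, one batch at a time, gives
\[
\E\exp\Big(\beta\sum_{t=1}^{8\ell}|Z_t(f)|\Big)\le e^{32\ell}.
\]
So for fixed $f$, outside an event of probability $e^{-8\ell}$,
\[
|E(f)|\le\frac2\ell\sum_t|Z_t(f)|\le\frac2\ell\cdot\frac{40\ell}\beta=\frac{80}\beta .
\]
Apply this at $4n$ equally spaced points. Every $f$ is within $1/(8n)$ of one of them, so Bernstein's inequality gives $\|E\|_\infty\le80/\beta+\frac\pi8\|E\|_\infty$. Thus $\|E\|_\infty\le160/\beta$.

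The total probability of failure is at most $2^{-4\ell}+4ne^{-8\ell}\le\delta/(3n)$. Otherwise, \eqref{eq:telescope} and Lemma~\ref{lem:operators} give
\[
\|P^\sharp-P\|_\infty\le\frac{160(1+C_0)}\beta+s2^{-\ell},\qquad\|\cD(P^\sharp-P)\|_1=\|\cD P_{2\ell+1}\|_1\le2C_0s^22^{-\ell}.
\]
Since $s\le n$ and $2^{-\ell}\le n^{-4}$, both bounds are at most $\eta$ once $\beta$ and $n$ are large in terms of $\eta$. A sufficiently large $C(\eta)$ ensures that $n$ is large enough and that $m\ge8\ell\beta^2s$.
\end{proof}

\subsection{Exact Interpolation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=c_0/100$. Apply Proposition~\ref{prop:golf} to the $2s+1\le3n$ polynomials $Q_0=\cR(u,0)$, $U_k$ and $V_k$. Each has $\|\cdot\|_\star\le C_0$ by Lemma~\ref{lem:operators}. With probability at least $1-\delta$, all the approximations exist.

Define $\cR^\sharp$ as we defined $\cR$, with $U_k^\sharp,V_k^\sharp$ in place of $U_k,V_k$. Then
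\[
\|\cR^\sharp w\|_\infty\le(1+\eta)\|w\|_1,\qquad\|\cD\cR^\sharp w-w\|_1\le\eta\|w\|_1 .
\]
Hence $\cD\cR^\sharp$ has an inverse of norm at most $2$ on $\ell_1$. In particular, polynomials supported on $T$ can take arbitrary values on $\Omega$. The polynomial
\[
Q=Q_0^\sharp+\cR^\sharp(\cD\cR^\sharp)^{-1}\cD(Q_0-Q_0^\sharp)
\]
is supported on $T$ and satisfies $\cD Q=\cD Q_0$ and $\|Q-Q_0\|_\infty\le4\eta$. Thus $Q(f_k)=u_k$, and $Q-Q_0$ vanishes together with its derivative on $\Omega$. Taylor's formula and two applications of Bernstein's inequality give
\[
|Q(f)-Q_0(f)|\le4\eta\min\{1,\tfrac12\pi^2n^2d(f)^2\}\le\tfrac15c_0\min\{1,n^2d(f)^2\}.
\]
By \eqref{eq:margin}, $|Q|<1$ outside $\Omega$. Proposition~\ref{prop:dual}(i) completes the proof.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{The Number of Samples}

Both examples below are variants of the Dirac comb, whose role in lower bounds is explained in \cite{CRT}. The second also uses the classical Riesz product.

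\begin{proof}[Proof of Theorem~\ref{thm:samples}]
Since $\log(n/\delta)=\log(s/\delta)+\log(n/s)$, one of two cases holds.

\emph{Case 1: $m\le\frac s{50}\log(s/\delta)$.} Take frequencies $k/s$ for $0\le k<s$, with $c_0=i$ and $c_k=1$ otherwise. Suppose that $T$ misses the residue class $a$ modulo $s$. Then the measure $\nu=\sum_ke^{-i2\pi ak/s}\delta_{k/s}$ has vanishing moments on $T$. For small complex $t$,
\[
\|\mu^\star+t\nu\|_{\TV}=\|\mu^\star\|_{\TV}+\Re\big(t\,(s\one_{a=0}-1-i)\big)+O(|t|^2).
\]
The linear term is not identically zero, so $\mu^\star$ is not a minimizer.

Each class has at most $4n/(3s)$ elements and $m\le n/100$. A given class is therefore missed with probability at least
\[
\Big(1-\frac3{2s}\Big)^m\ge e^{-3m/s}\ge\sqrt{\delta/s}.
\]
The numbers of elements of a uniformly random $m$-set in disjoint classes are negatively associated~\cite{JP}. In particular, the probability that all are positive is at most the product of the individual probabilities. So $T$ meets every class with probability at most $e^{-\sqrt{s\delta}}\le e^{-\sqrt{2\delta}}<1-\delta$.

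\emph{Case 2: $m\le\frac s{50}\log(n/s)$.} Let $r=\lfloor s/2\rfloor$. Take frequencies $k/(2r)$ for $0\le k<2r$, with $c_k=1/r$ for even $k$ and $c_k=i/r$ for odd $k$. Then $\|\mu^\star\|_{\TV}=2$. The sample $x^\star_j$ vanishes unless $r$ divides $j$, and
\[
x^\star_{rt}=1+i(-1)^t=:\sqrt2\,e^{i2\pi\theta_t}.
\]
Let $N=\lceil n/r\rceil\in[2n/s,6n/s]$ and $T'=\{t:rt\in T\}\subset\{0,\dots,N-1\}$. A \emph{relation} is an identity $\sum_{t\in T'}\epsilon_tt=0$ with integers $|\epsilon_t|\le4$, not all zero. In a relation with $k$ nonzero coefficients, the last index is determined by the coefficients and the other indices. So the expected number of relations is at most
\[
\sum_{k\ge1}\frac{8^kN^{k-1}}{k!}\Big(\frac mn\Big)^k<\frac{e^{48m/s}}N\le\frac{n/s}N\le\frac12 .
\]
Hence there is no relation with probability greater than $1/2\ge\delta$.

On that event, let $K_4(f)=\sum_{|l|\le3}(1-|l|/4)e^{i2\pi lf}\ge0$ and
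\[
d\mu(f)=\frac{4\sqrt2}3\prod_{t\in T'}K_4(rtf-\theta_t)\,df .
\]
Expanding the product shows that $\mu$ has mass $4\sqrt2/3<2$. Its moment of index $rt$ is $\sqrt2e^{i2\pi\theta_t}$ for $t\in T'$, and its moments vanish at indices not divisible by $r$. Thus $\mu$ is feasible and $\mu^\star$ is not a minimizer.
\end{proof}

\subsection{The Separation}

For an integer $N$, put
\[
L=N+\tfrac34,\qquad t_k=k-\tfrac18,\qquad\theta_k=\pi t_k/L\qquad(1\le k\le N).
\]
Consecutive points of the periodic set $\{t_k+lL\}$ are at distance $1$ or $7/4$. The next lemma is proved in Appendix~\ref{app:obstruction}.

\begin{lemma}\label{lem:obstruction}
For all large $N$ there is a set $I\subset\{1,\dots,N\}$ such that no polynomial $H(\theta)=\sum_{|j|\le N}h_je^{i2j\theta}$ satisfies both $0\le H\le1$ on $\R$ and $H(\theta_k)=\one_{k\in I}$ for all $k$.
\end{lemma}

The point is that an $L$-periodic function cannot use the bandwidth between $N/L$ and $(N+1)/L$, and that $(N+1)/L>1$.

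\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
Fix $N$ and $I$ as in the lemma, and fix $\sigma$ with $1<\sigma<(N+1)/L$. Let $\epsilon_k=1$ for $k\in I$ and $\epsilon_k=-1$ otherwise. We claim that for some $R$, no $g\in\cB_\sigma$ satisfies
\begin{equation}\label{eq:finite}
g(t_k+lL)=\epsilon_k,\qquad1\le k\le N,\quad0\le l<R .
\end{equation}
Otherwise Lemma~\ref{lem:periodize} would give $g(t)=\sum_{|j|\le N}a_je^{i2\pi jt/L}$ with $|g|\le1$ on $\R$ and $g(t_k)=\epsilon_k$. Then $H(\theta)=\frac12(1+\Re g(L\theta/\pi))$ would contradict Lemma~\ref{lem:obstruction}.

Fix such an $R$, let $s_0=NR$, and take the signal with
\[
f_{k,l}=\frac{2\sigma(t_k+lL)}{n-1},\qquad c_{k,l}=\epsilon_ke^{-i\pi(n-1)f_{k,l}} .
\]
For large $n$ all frequencies lie in $[0,1/2]$, so $\Delta_f\ge2\sigma/(n-1)$. Suppose that $\mu^\star$ solves \eqref{eq:tv}, and take $Q$ from Proposition~\ref{prop:dual}(ii). The maximum principle, applied to the underlying algebraic polynomial and to its reversal, gives
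\[
|e^{-i\pi(n-1)f}Q(f)|\le e^{\pi(n-1)|\Im f|},\qquad f\in\C .
\]
Substituting $f=2\sigma z/(n-1)$ into $e^{-i\pi(n-1)f}Q(f)$ yields a function in $\cB_\sigma$ that satisfies \eqref{eq:finite}. This is a contradiction.
\end{proof}

\section{Conclusion and Future Work}

For separated frequencies with arbitrary coefficients, atomic norm minimization needs on the order of $s\log(n/\delta)$ random samples, as $\ell_1$ minimization does on the grid. The smallest constant $c$ for which separation $c/n$ suffices asymptotically satisfies $2<c\le2.4$, with either random or complete data.

We have not determined this constant. The density $\rho$ and the path of Gram matrices were chosen to keep the verification short, and other choices may lower the upper bound. The proof of Theorem~\ref{thm:resolution} does not evaluate $\sigma$, and the constant $C$ in Theorem~\ref{thm:main} is large. It would also be of interest to extend the results to noisy samples and to several dimensions.

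\appendix

\section{Proof of Lemma~\ref{lem:positive}}\label{app:positive}

We first give a sufficient condition for $\cN[\Phi]\succeq0$ when $\Phi$ is a quartic with a double zero. Write $t_+=\max\{t,0\}$.

\begin{lemma}\label{lem:quartic}
Let $\Phi(y)=\sum_{k=2}^4\phi_k(y-y_0)^k$ with $y_0\in[0,1]$. Suppose that, for both choices of sign,
\begin{equation}\label{eq:criterion}
2\phi_2+\tfrac23\phi_4\ge\frac{4\,(\pm3\phi_3+4\phi_4z)_+}{6z+9}\qquad\text{for all }z>\pm(\tfrac12-y_0).
\end{equation}
Then $\cN[\Phi]\succeq0$.
\end{lemma}

\begin{proof}
We construct an integrable function $e\ge0$ whose Fourier transform $\hat e(\xi)=\int e(y)e^{-i2\pi\xi y}dy$ equals $\widetilde\Phi(\xi)$ for $|\xi|\ge1$ and $\int_0^1\Phi$ for $\xi=0$. Then $\cN[\Phi]=[\hat e(\xi_j-\xi_k)]\succeq0$.

\emph{Step 1: bounds on the trigamma function.} Let $\Psi(z)=\sum_{k\ge0}(z+\frac12+k)^{-2}$. For $z>-1/2$, put
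\[
x=z+\tfrac12,\qquad\chi(z)=\frac1{\Psi(z)}-z,\qquad r(z)=\frac1{12\chi(z)}-z .
\]
We claim that
\begin{equation}\label{eq:r}
\chi(z)>0,\qquad0\le r(z)\le\frac4{6z+9}.
\end{equation}
Let $\Psi_1(z)=\frac1x+\frac1{2x^2}+\frac1{6x^3}$ and $\Psi_2(z)=z/(z^2+\frac1{12})$. Then
\[
\Psi_1(z)-\Psi_1(z+1)=\frac1{x^2}+\frac1{6x^3(x+1)^3},\qquad\Psi_2(z)-\Psi_2(z+1)=\frac{x^2-\frac13}{x^4-\frac13x^2+\frac19}<\frac1{x^2}.
\]
Telescoping gives $\Psi_2\le\Psi\le\Psi_1$. The upper bound yields $\chi\ge(x+1)/(12x^2+6x+2)>0$, and hence $r\le2/(3x+3)=4/(6z+9)$. For $z>0$ the lower bound yields $\chi\le1/(12z)$, so $r\ge0$. For $z\le0$, the inequality $r\ge0$ follows from $\chi>0$.

\emph{Step 2: the function $e$.} Use the variable $z=y-y_0+\frac12$, and define
\begin{align*}
A_\pm(z)&=2\phi_2\pm3\phi_3z+\phi_4(4z^2+\tfrac23),\\
B_\pm(z)&=2\phi_2z\pm\phi_3(3z^2+\tfrac14)+\phi_4(4z^3+z)=zA_\pm(z)+\tfrac1{12}(\pm3\phi_3+4\phi_4z).
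\end{align*}
Then $\Phi(y)-\Phi(y+1)=-B_+(z)$. Let $\omega(z)=\pi^{-2}\cos^2\pi z$ and
\begin{equation}\label{eq:e}
e(y)=\big(\Phi(y)-\Phi(y+1)\big)\one_{y>0}+\omega(z)\big(A_+(z)+B_+(z)\Psi(-z)\big).
\end{equation}
Put $\Gamma_\pm=A_\pm-B_\pm\Psi$. We have $\Psi(z)+\Psi(-z)=1/\omega(z)$, $A_+(z)=A_-(-z)$ and $B_+(z)=-B_-(-z)$. Therefore
\begin{equation}\label{eq:e2}
e(y)=\begin{cases}\omega(z)\,\Gamma_+(z),&y>0,\\ \omega(z)\,\Gamma_-(-z),&y<0.\end{cases}
\end{equation}
In the first case $z>\frac12-y_0$, and in the second $-z>-(\frac12-y_0)$. Using $1-z\Psi=\Psi\chi$ and $1/(12\chi)=z+r$, we find
\[
\Gamma_\pm(z)=\Psi(z)\chi(z)\Big(2\phi_2+\tfrac23\phi_4-(\pm3\phi_3+4\phi_4z)\,r(z)\Big).
\]
By \eqref{eq:criterion} and \eqref{eq:r}, $e\ge0$. As $z\to\infty$ the last factor is bounded and $\Psi\chi=O(z^{-2})$. Hence $e(y)=O(y^{-2})$ as $|y|\to\infty$.

\emph{Step 3: its Fourier transform.} The function $\omega(z)\Psi(-z)$ is a sum of translates of $(\sin\pi z/\pi z)^2$ and is bounded by one. So $e$ is locally bounded, and thus integrable. The distributional Fourier transforms of $\omega(z)\Psi(-z)$ and of $\omega(z)$ are supported in $[-1,1]$, and multiplication by polynomials preserves this property. The second term of \eqref{eq:e} therefore contributes nothing to $\hat e(\xi)$ for $|\xi|>1$. Away from the origin, the transform of the first term is $\widetilde\Phi$. By continuity, $\hat e=\widetilde\Phi$ for $|\xi|\ge1$.

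It follows that $\sum_{k\in\Z}e(y+k)$ and $\Phi(y)$ have the same Fourier coefficients on $(0,1)$ at every nonzero index. Both are continuous there, so they differ by a constant. Let $y\to y_0$ within $(0,1)$. In \eqref{eq:e2} for the term $e(y+k)$, the argument of $\Gamma_\pm$ tends to $|k+\frac12|$, where $\Gamma_\pm$ is finite, and $\omega$ tends to zero. The series converges uniformly, so its sum tends to $0=\Phi(y_0)$. The constant is therefore zero, and $\hat e(0)=\int_0^1\Phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
For $\Phi=F$, take $y_0=0$ and $(\phi_2,\phi_3,\phi_4)=(\frac32,-2,\frac12)$. The left side of \eqref{eq:criterion} is $10/3$. The right side is at most $4(6+2z)/(6z+9)$, which is at most $10/3$ for $z\ge-1/2$. Hence $\cN[F]\succeq0$.

Next let $0\le a\le a_0:=(\sqrt3-1)/2$. At the point $y_0=1-a$,
\[
F=a-\tfrac32a^2+\tfrac12a^4,\qquad-F'=1-3a+2a^3,\qquad-F''=3-6a^2 .
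\]
With these values, set
\[
\lambda=\frac{F'}{FF''-(F')^2},\qquad v=\frac{F''}{FF''-(F')^2}.
\]
Then the quartic $\Phi(y)=(1+\lambda F'(y)-vF(y))/v$ has a double zero at $y_0$, and
\[
\phi_2=\tfrac32-3a^2-6a\lambda/v,\qquad\phi_3=2a+2\lambda/v>0,\qquad\phi_4=-\tfrac12 .
\]
For the minus sign in \eqref{eq:criterion} we have $z>0$, so the right side vanishes. For the plus sign we have $z>a-\frac12$, so the right side is at most $\frac23(3\phi_3+1-2a)$. Thus \eqref{eq:criterion} holds whenever
\[
\phi_2-\phi_3+\tfrac23a\ge\tfrac12 .
\]
We need five values of $a$. Entries that are not exact are truncated.
\begin{center}
\begin{tabular}{|c|ccc|cc|cc|c|}
\hline
$a$&$F$&$-F'$&$-F''$&$\lambda$&$v$&$\phi_2$&$\phi_3$&$\phi_2-\phi_3+\frac23a$\\
\hline
$0$&$0$&$1$&$3$&$1$&$3$&$1.5$&$0.666$&$0.83$\\
$0.1$&$0.08505$&$0.702$&$2.94$&$0.945$&$3.957$&$1.326$&$0.677$&$0.71$\\
$0.2$&$0.1408$&$0.416$&$2.76$&$0.740$&$4.913$&$1.199$&$0.701$&$0.63$\\
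$0.3$&$0.16905$&$0.154$&$2.46$&$0.350$&$5.596$&$1.117$&$0.725$&$0.59$\\
$a_0$&$0.17403$&$0$&$2.196$&$0$&$5.745$&$1.098$&$0.732$&$0.61$\\
\hline
\end{tabular}
\end{center}
So the five exact pairs $(\lambda,v)$ belong to the convex set
\[
\mathcal K=\{(\lambda,v):\cN[1+\lambda F'-vF]\succeq0\}.
\]
Because $\cN[F]\succeq0$, decreasing $v$ preserves membership in $\mathcal K$. In particular $(0,v)\in\mathcal K$ for $v\le5.74$. For such $v$, convexity shows that moving $\lambda$ toward zero also preserves membership. Hence $\mathcal K$ contains the polygonal line through
\[
(1,3),\quad(0.94,3.95),\quad(0.74,4.91),\quad(0.35,5.59),\quad(0,5.74).
\]
Let $v(\lambda)$ be the function with this graph. Then
\begin{align*}
\int_0^1\frac{d\lambda}{v(\lambda)}&=\frac{0.06}{0.95}\log\frac{3.95}3+\frac{0.20}{0.96}\log\frac{4.91}{3.95}+\frac{0.39}{0.68}\log\frac{5.59}{4.91}+\frac{0.35}{0.15}\log\frac{5.74}{5.59}\\
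&<0.01738+0.04533+0.07440+0.06180<0.199 .\qedhere
\end{align*}
\end{proof}

\section{Proof of Lemma~\ref{lem:obstruction}}\label{app:obstruction}

\begin{proof}
Fix $\theta^*$ with $\cot(\theta^*-\pi/4)=-3/4$. The function
\begin{equation}\label{eq:gain}
\theta\mapsto\big(\cot(-\theta)+\tfrac34\cot\theta\big)^2-\big(\cot(\theta^*-\theta)+\tfrac34\cot\theta\big)^2
\end{equation}
equals $1/16$ at $\pi/4$. Choose $\varepsilon\in(0,0.1)$ so that it is at least $1/20$ for $|\theta-\pi/4|\le\varepsilon$. Let $I=\{k:|\theta_k-\pi/4|\le\varepsilon\}$, so that $|I|$ is of order $L$. All error terms below are uniform in $k\in I$ as $N\to\infty$.

Suppose that $H$ has the stated properties. Each $\theta_k$ is an extremum of $H$, so $H'(\theta_k)=0$. Define
\[
A(\theta)=\prod_{j=1}^N2\sin(\theta-\theta_j),\qquad b_k=\frac{A''(\theta_k)}{2A'(\theta_k)}=\sum_{j\ne k}\cot(\theta_k-\theta_j).
\]
The meromorphic function $H/A^2$ has period $\pi$ and is bounded as $\Im\theta\to\pm\infty$. Its singularities at $\theta_k$ with $k\notin I$ are removable. For $k\in I$, its principal part at $\theta_k$ is
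\[
\frac1{A'(\theta_k)^2}\Big(\frac1{(\theta-\theta_k)^2}-\frac{2b_k}{\theta-\theta_k}\Big).
\]
Liouville's theorem therefore gives
\begin{equation}\label{eq:fractions}
\frac{H(\theta)}{A(\theta)^2}=\mathrm{const}+\sum_{k\in I}\frac{\big(\cot(\theta-\theta_k)-b_k\big)^2}{A'(\theta_k)^2}.
\end{equation}

We estimate the quantities in this formula. For $k\in I$, cancelling opposite terms and then pairing $j$ with $N-j$ gives
\begin{align}
b_k=-\sum_{j=k}^{N-k}\cot\frac{\pi j}L&=-\frac12\sum_{j=k}^{N-k}\Big(\cot\frac{\pi j}L-\cot\frac{\pi(j+\frac34)}L\Big)\nonumber\\
&=-\frac38\int_{\theta_k}^{\pi-\theta_k}\frac{d\theta}{\sin^2\theta}+O(1/L)=-\frac34\cot\theta_k+O(1/L).\label{eq:bk}
\end{align}

Next let $\Lambda(t)=\log|2\sin(\pi t/L)|$. Its integral over a period is zero, and $|\Lambda''(t)|=O(\operatorname{dist}(t,L\Z)^{-2})$. The unit intervals centered at the $t_j$ tile $[\frac38,L-\frac38]$. In each of the next two sums, the midpoint rule on these intervals therefore has total error $O(1)$:
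\begin{align*}
\log|A(0)|&=\sum_j\Lambda(t_j)=-\int_{-3/8}^{3/8}\Lambda(t)\,dt+O(1)=\tfrac34\log L+O(1),\\
\log\tfrac12|A'(\theta_k)|&=\sum_{j\ne k}\Lambda(t_j-t_k)=-\int_{-1/2}^{1/2}\Lambda(t)\,dt-\int_{-3/8}^{3/8}\Lambda(t-t_k)\,dt+O(1)\\
&=\log L+O(1).
\end{align*}
Thus $A(0)^2/A'(\theta_k)^2$ is of order $L^{-1/2}$ for $k\in I$.

Finally, subtract \eqref{eq:fractions} at $\theta^*$ from \eqref{eq:fractions} at $0$. The value at $\theta^*$ is nonnegative, by continuity if $\theta^*$ is a removable singularity. By \eqref{eq:gain} and \eqref{eq:bk}, for large $N$ each numerator is larger at $0$ than at $\theta^*$ by at least $1/40$. Hence
\[
1\ge H(0)\ge\frac1{40}\sum_{k\in I}\frac{A(0)^2}{A'(\theta_k)^2}\ge c\sqrt L
\]
for a constant $c>0$. This is impossible for large $N$.
\end{proof}

\end{document}
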